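\documentclass{article}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newenvironment{proof}{\paragraph*{Proof}}{\hfill$\square$\par\medskip}

\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\F{{\mathbb F}}
\newcommand\HH{{\mathcal H}}
\newcommand\XX{{\mathcal X}}
\newcommand\EE{{\mathcal E}}
\newcommand\LL{{\mathcal L}}
\newcommand\h{{\mathrm h}}
\newcommand\SL{{\mathrm{SL}}}
\newcommand\PSL{{\mathrm{PSL}}}
\newcommand\tr{{\mathrm{tr}\,}}
\newcommand\dv{{\mathrm{div}\,}}
\newcommand\eps\varepsilon
\newcommand\ph\varphi
\newcommand\la\langle
\newcommand\ra\rangle

\title{Heights on $X_0(p)$ and Split Cartan Structures over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

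\begin{document}
\maketitle

\begin{abstract}
We show that a point of bounded degree on $X_0(p)$ has height at most $p^{19/20}$ when $p$ is large, unless a Galois conjugation reverses its isogeny. We deduce a positive answer to Serre's uniformity question in the split Cartan case over all number fields, with a bound depending only on the degree. We also prove that over a fixed number field, and uniformly over quadratic fields, a non-CM elliptic curve with an isogeny of large prime degree is isogenous to one of its conjugates.

\medskip
AMS Mathematics Subject Classification 11G18 (primary), 11G05, 11G50 (secondary).
\end{abstract}

\section{Introduction}

Let $p$ be a prime number and $X_0(p)$ the modular curve classifying pairs $(E,C)$, where $E$ is an elliptic curve and $C$ a subgroup of order $p$. Let $Y_0(p)$ be the complement of the two cusps, and $w$ the Atkin--Lehner involution, which replaces $E\to E/C$ by the dual isogeny. For $x=(E,C)$ and $n$ prime to $p$, let $M_nx$ be the sum of the points $(E/C',(C+C')/C')$, where $C'$ runs over the cyclic subgroups of order $n$.

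Call a point $x\in Y_0(p)(\bar\Q)$ without complex multiplication (CM) \textsl{reversible} if some Galois conjugate of $x$ belongs to $wM_nx$ for some $n$. The curve $E$ is then linked to one of its conjugates by a cyclic isogeny of degree $np$. The basic examples are the non-CM quadratic points above rational points of $X_0(p)/w$. Our first result bounds the absolute logarithmic height of the other points.

\begin{theorem}\label{thh}
For every $d\ge1$ there is a constant $p_0(d)$ with the following property. Let $p>p_0(d)$, and let $x$ be a non-CM, non-reversible point of $Y_0(p)$ of degree at most $d$ over $\Q$. Then
$$
\h(j(x))\le p^{19/20},
$$
and $j(x)$ is an algebraic integer.
\end{theorem}

For $d=1$, integrality is the main step in Mazur's isogeny theorem \cite{Ma78}. For $d=2$, Parent \cite{Pa18} obtained the height bound $O(p^5\log p)$ for all points not coming from $(X_0(p)/w)(\Q)$, assuming Brumer's conjecture on the winding quotient. For the applications it is essential that the exponent be smaller than $1$.

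Serre \cite{Se72} proved that the Galois representation $\rho_{E,p}$ on the $p$-torsion of a non-CM elliptic curve $E$ over a number field $K$ is surjective for large $p$. He asked whether the threshold can be chosen to depend only on $K$. One has to exclude three kinds of images: Borel subgroups, and normalizers of split and of non-split Cartan subgroups. Over $\Q$ the first case is Mazur's theorem. In the second, Bilu and Parent treated level $p^3$ in \cite{BP08}, which is our starting point, and level $p$ in \cite{BP11}; see \cite{BPR13,BD19} for the small primes. Le Fourn \cite{LF16} extended this to $\Q$-curves over imaginary quadratic fields. We settle the split case over all number fields.

\begin{theorem}\label{tsp}
For every $d\ge1$ there is a constant $p_1(d)$ with the following property. If $E$ is a non-CM elliptic curve over a number field of degree at most $d$ and $p>p_1(d)$, then the image of $\rho_{E,p}$ is not contained in the normalizer of a split Cartan subgroup.
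\end{theorem}

Equivalently, for large $p$ all points of degree at most $d$ on $X_{\rm split}(p)$ are cusps or CM points.

\begin{corollary}\label{csq}
If a non-CM elliptic curve over a number field of degree at most $d$ has a cyclic isogeny of degree $n$ over this field, then the largest square dividing $n$ is bounded in terms of $d$.
\end{corollary}

In the Borel case, Momose \cite{Mo95} and Larson and Vaintrob \cite{LV14} classified the isogeny characters over a fixed field $K$. Under the Generalized Riemann Hypothesis this bounds $p$, provided that $K$ contains no Hilbert class field of an imaginary quadratic field. With neither assumption, we prove the following.

\begin{theorem}\label{tis}
For every number field $K$ there is a constant $p_2(K)$ such that all non-CM points of $Y_0(p)(K)$ are reversible when $p>p_2(K)$. One constant works for all quadratic fields.
\end{theorem}

Thus the uniform boundedness of prime isogeny degrees over quadratic fields is reduced to Elkies' conjecture \cite{El04} on the degrees of $\Q$-curves. We prove nothing about reversible points or about the non-split case. Our constants are not explicit, because Proposition~\ref{port} is proved by contradiction.

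\c{T}urca\c{s} \cite{Tu26} has just derived a complete answer to Serre's question from the weak Bombieri--Lang conjecture. He reports \cite[\S1.4]{Tu26} that on 7 December 2026 Alp\"oge announced proofs of that conjecture and of an explicit bound in Serre's question, in a release that gives the statements and omits the proofs. If confirmed, these claims would imply the four statements above. The present proofs are unconditional and make no use of them.

Over $\Q$ one combines a formal immersion argument with Runge's method. The former needs all conjugates of the point to reduce to cusps, and the latter needs few archimedean places, so we use neither. Let $D=\sum(y-wy)$, the sum being over the conjugates of $x$. By the theorem of Kolyvagin and Logachev, $D$ is almost killed by a Hecke operator $1+\sum r_nM_n$, which is a mollified approximation to $L(f,1)$. If $x$ has large height, we show that the N\'eron--Tate pairing $\la D,D\ra$ is large while $\sum r_n\la D,M_nD\ra$ is small, which is absurd.

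Upper bounds for the pairing of two points come from Mumford's inequality \cite{Mu65}, already used in \cite{Pa18}. The main work is to obtain lower bounds. After some preparation in Sections~\ref{sest},~\ref{scor} and~\ref{slio}, we get them from auxiliary functions in two variables, in the tradition of Thue and Vojta \cite{Vo91}. In Section~\ref{sort} the function comes from a modular surface of fixed level, of the kind used in \cite{BT16}. In Section~\ref{slon} it is built on $X_0(p)^2$. The bounds of these two sections hold for points of arbitrary degree. Theorem~\ref{thh} is proved in Section~\ref{sproof}. In Section~\ref{sapp} we compare it with isogeny estimates, as Bilu and Parent did with their bounds.

\subsection{Notation, conventions}

The prime $p$ is always larger than a suitable absolute constant. Implied constants are absolute unless a subscript indicates otherwise. We write $X=X_0(p)$, $Y=Y_0(p)$ and $\Gamma=\Gamma_0(p)/\pm1$. The genus of $X$ is $g\sim p/12$, its Jacobian is $J$, and $\HH$ is the upper half-plane.

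A sum $\sum_v$ runs over the places of a number field $k$ over which all the objects are defined, with the weights $[k_v:\Q_v]/[k:\Q]$. Absolute values extend the usual ones on $\Q$. For $a\in Y(\bar\Q)$ we put $\h(a)=\h(j(a))$. By comparison with the Faltings height, the invariants of $n$-isogenous curves satisfy
\begin{equation}\label{eiso}
\h(j')\ll \h(j)+\log 2n .
\end{equation}

We regard $M_n$ and $wM_n$ as irreducible curves on $X\times X$ and call them the \textsl{modular correspondences}. They have degree $\psi(n)=n\prod_{\ell\mid n}(1+1/\ell)$ over each factor. The diagonal is $M_1$, and the usual Hecke operator is $T_n=\sum_{e^2\mid n}M_{n/e^2}$. Two non-CM curves are linked by at most one cyclic isogeny, up to sign. Hence a pair of non-CM points lies on at most one modular correspondence, and is a smooth point of it.

For divisors $A,B$ on $X_{\bar\Q}$ we denote by $\la A,B\ra$ the N\'eron--Tate pairing of $A-(\deg A)\infty$ and $B-(\deg B)\infty$, and we put $\|A\|^2=\la A,A\ra$. Since $0-\infty$ is torsion, the cusps and the fibres of $j$ pair trivially with everything. The modular correspondences are self-adjoint.

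\section{Estimates for the N\'eron--Tate Pairing}\label{sest}

We need rough versions of formulas found in \cite{GZ86,Pa18}, with error terms that are small compared with $p$.

\subsection{Local Distances}

To $a\in Y(\bar\Q)$ and a place $v$ we attach an open unit disc mapping to $X$, with a coordinate $u$ vanishing over $a$.

Let $v$ be finite. The Deligne--Rapoport model $\XX$ of $X$ is smooth over $\Z[1/p]$. Its fibre at $p$ consists of two lines, one through each cusp. They cross at the supersingular points, where the local equation is $xy=p^e$ with $e\le3$ \cite{DR73}. Extend scalars to the ring of integers at $v$ and take the minimal resolution. Our disc is the residue disc of $a$ on this regular model. For $b\ne a$ we put $I_v(a,b)=-\log|u(b)|_v$ if $b$ lies in the disc, and $I_v(a,b)=0$ otherwise. If $a$ meets a cusp, then $j(a)$ or $j(wa)$ has a pole $p$ times as deep. Hence
\begin{equation}\label{ecusp}
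\sum_{v\nmid\infty}I_v(a,0+\infty)\le(\h(a)+\h(wa))/p .
\end{equation}

Let $v$ be infinite, and let $\tau,\tau'\in\HH$ lie above $a$ and $b$. We take $u(z)=(z-\tau)/(z-\bar\tau)$ and put
$$
I_v(a,b)=\sum_{\gamma\in\Gamma}\log^+\frac1{10|u(\gamma\tau')|}.
$$
Let $\eta_v(a)$ be the maximum of $1$ and of the imaginary parts of the points above $a$ and $wa$. Then $\eta_v(a)\ll1+(\log^+|j(a)|_v+\log^+|j(wa)|_v)/p$, so
\begin{equation}\label{eeta}
\sum_{v\mid\infty}\eta_v(a)\ll1+\h(a)/p .
\end{equation}
By Margulis' lemma, the elements of $\Gamma$ moving $\tau$ by less than a suitable absolute constant generate a cyclic group. It has order at most $3$ or is parabolic. In the latter case the $m$-th power of a generator moves $\tau$ by $\gg\min(1,|m|/\eta_v(a))$. Consequently a hyperbolic disc of radius $r$ contains $\gamma\tau$ for $O(e^r\eta_v(a))$ elements $\gamma$, and
\begin{equation}\label{epar}
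\sum_{\gamma\ne1\text{ not elliptic}}\log^+\frac1{|u(\gamma\tau)|_*}\ll\eta_v(a),
\qquad\text{where } |\cdot|_*=10|\cdot| .
\end{equation}

We put $I=\sum_vI_v$ and extend by bilinearity. Thus $I(a,b)\ge0$ for $a\neq b$. Call $a$ \textsl{unramified} if $j-j(a)$ is a local parameter at $a$. This means that $j(a)\ne0,1728$, or that $a$ is one of the at most four elliptic points of $X$. For such $a$ we put
$$
I_v(a,a)=\lim_{b\to a}\bigl(I_v(a,b)+\log|j(b)-j(a)|_v\bigr).
$$

\begin{proposition}\label{pmum}
Let $a,b\in Y(\bar\Q)$ be distinct, or equal and unramified. Then
$$
\la a,b\ra=-I(a,b)+O\bigl(\log p+(\h(a)+\h(b))/p\bigr).
$$
\end{proposition}

\begin{proof}
Choose distinct $c,c'\in\{1,2,3,4\}$ different from $j(a)$ and $j(b)$. Put $A=a-j^*(c)/(p+1)$ and $B=b-j^*(c')/(p+1)$. Then $\la a,b\ra=\la A,B\ra$ is the sum of the local N\'eron pairings, which for $a=b$ are regularized as above \cite{Gr86}.

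At a finite place $v\nmid p$ the local pairing is $-I_v(A,B)$. At $v\mid p$ one must add the energy pairing of the images of $A$ and $B$ in the metrized dual graph. These measures have bounded total variation and the graph has diameter $O(\log p)$. So the correction is $O(\log p)$.

At an infinite place the local pairing is $-G(A,B)$, where
$$
G=2\pi\int_0^\infty\bigl(k_t-\mathrm{vol}(\Gamma\backslash\HH)^{-1}\bigr)\,dt
$$
and $k_t$ is the heat kernel of $\Gamma\backslash\HH$. Indeed, $G(A,\cdot)$ is harmonic off $A$, has the right singularities, and is square integrable, hence bounded, near the cusps. The heat kernel of $\HH$ at distance $r$, integrated over $0<t<1$ and multiplied by $2\pi$, equals $\log^+(1/|u|_*)+O(e^{-r^2/5})$, where $|u|=\tanh(r/2)$. By the count of orbit points, the range $t<1$ contributes $I_v(a,b)+O(\eta_v(a)+\eta_v(b))$ to $G(a,b)$. The same count gives $k_1(a,a)\ll\eta_v(a)$. By Selberg's bound $\lambda_1\ge3/16$, the range $t>1$ contributes $O(\sqrt{k_1(a,a)k_1(b,b)})$. Thus $G(a,b)=I_v(a,b)+O(\eta_v(a)+\eta_v(b))$.

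With (\ref{eeta}) we obtain $\la A,B\ra=-I(A,B)+O(\log p+(\h(a)+\h(b))/p)$. Finally, $I_v(a,j^*(c'))$ is bounded by the logarithmic proximity of $j(a)$ to $c'$, up to absolute constants at the infinite places. So $I(a,j^*(c'))\ll1+\h(a)$. Likewise $I(j^*(c),b)\ll 1+\h(b)$ and $I(j^*(c),j^*(c'))\ll p$.
\end{proof}

\subsection{The Height of a Point}

If $j(a)\ne0,1728$, put $\Omega(a)=-\sum_v\log|dj/du|_v$, the derivative being taken at $u=0$.

\begin{proposition}\label{padj}
Let $a$ be unramified and $H=\h(a)+\log p$. Then $\|a\|^2\ll H$. If $j(a)\ne0,1728$, then $\Omega(a)\ll H$ and
$$
\|a\|^2=\h(a)/6+O\bigl(\sqrt{H\log p}+H/p\bigr).
$$
\end{proposition}

\begin{proof}
Let $\EE$ be the sum of the elliptic points, those of order $e$ having weight $1-1/e$. On $X$ we have
$$
\dv(dj)=\tfrac23j^*(0)+\tfrac12j^*(1728)-j^*(\infty)-\EE-(0+\infty).
$$
The $q$-expansions show that the only vertical component of $\dv(dj)$ on $\XX$ is the line through the cusp $0$ above $p$, with multiplicity one. Hence, for $j=j(a)\ne0,1728$ and finite $v$,
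\begin{equation}\label{edj}
-\log\Bigl|\frac{dj}{du}\Bigr|_v=-\tfrac23\log|j|_v-\tfrac12\log|j-1728|_v+\tfrac16\log^+|j|_v-I_v(a,\EE+0+\infty).
\end{equation}
At $v\mid p$ there is an error $O(\log p)$, coming from this line and from the exceptional curves. For infinite $v$ use $|dj/d\tau|=2\pi|j|^{2/3}|j-1728|^{1/2}|\Delta|^{1/6}$ in the fundamental domain of $\SL_2(\Z)$. It gives (\ref{edj}) without the last term, with an error $O(\log(2+\log^+|j|_v))$. By the product formula and (\ref{ecusp}),
$$
\Omega(a)=\h(a)/6-\sum_{v\nmid\infty}I_v(a,\EE)+O(\log p+\log H+H/p).
$$
For finite $v$ we have $I_v(a,a)=\log|dj/du|_v$. For infinite $v$ one must add $-\log10$ and the terms $\gamma\ne1$. By (\ref{epar}), their sum is non-negative and $O(I_v(a,\EE)+\eta_v(a))$. Therefore $\Omega(a)\ll H$ and $\|a\|^2\ll H$, and
\begin{equation}\label{enorm}
\|a\|^2=\h(a)/6+O\bigl(I(a,\EE)+\log p+\log H+H/p\bigr).
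\end{equation}

Now let $z$ be an elliptic point, say with $j(z)=0$. Letting $a$ tend to $z$ in (\ref{edj}), we get $-\frac13I_v(z,z)\le-\frac12\log|1728|_v$ for finite $v$, up to $O(\log p)$ when $v\mid p$. At infinity $I_v(z,z)=O(1)$. The case $j(z)=1728$ is the same. So $\|z\|^2\ll\log p$. Proposition~\ref{pmum} and the Cauchy--Schwarz inequality now give $I(a,\EE)\ll\sqrt{H\log p}+H/p$, which we insert in (\ref{enorm}).
\end{proof}

\section{Modular Correspondences}\label{scor}

Let $F_1,F_2$ be fibres of the two projections of $X\times X$. For a divisor $A$, let $A'$ be the component of its numerical class orthogonal to $F_1$ and $F_2$. By the Hodge index theorem, the intersection form is negative definite on these components. If $M$ is an irreducible curve of degrees $a_i=M\cdot F_i\ge1$, the adjunction and Hurwitz formulas give
\begin{equation}\label{eself}
M^2=2a_1a_2+(M')^2\ge-(2g-2)\min(a_1,a_2).
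\end{equation}

The next lemma adapts an argument used for automorphisms in \cite{KM88}. For correspondences commuting with a Hecke operator, see also \cite{CU03}.

\begin{lemma}\label{lrig}
An irreducible complex curve $M\subset X\times X$ with $1\le\min(a_1,a_2)<p/700$ is a modular correspondence.
\end{lemma}

\begin{proof}
We may assume that the divisors $Mx$ have degree $a<p/700$. The ring $\mathrm{End}(J_\C)$ is commutative \cite[II.9.5]{Ma77}. Hence for $x,x'\in X(\C)$ the effective divisors $MT_2x+T_2Mx'$ and $MT_2x'+T_2Mx$ are linearly equivalent. Their degree $6a$ is smaller than the gonality of $X$, which is at least $7(p+1)/800$ \cite{Ab96}. So they are equal, and $MT_2x-T_2Mx$ is independent of $x$. A given point lies in the support of $MT_2x+T_2Mx$ for only finitely many $x$. Therefore $MT_2=T_2M$ as cycles. The same follows for the transpose of $M$.

All $T_2$-orbits in $Y$ are infinite. The set of $x\in Y$ such that $Mx$ contains a cusp is finite and $T_2$-stable, hence empty. The same holds for the transpose. Let $\tilde M$ be the inverse image of $M$ in $\HH^2$. For each local branch $\beta$ of $\tilde M$ and each matrix $\alpha$ occurring in $T_2$, the commutation relation provides $\alpha'\in\PSL_2(\R)$ such that $(\alpha,\alpha')\beta$ is again a branch of $\tilde M$. So the set of $x\in Y$ above which some branch is not the graph of a local isomorphism is $T_2$-stable. Being finite, it is empty.

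It follows that each component of $\tilde M$ is the graph of an automorphism of $\HH$. This automorphism commensurates $\Gamma$, so it comes from a rational matrix $\alpha$. The degree of $M$ is divisible by $p$ unless $\alpha$ normalizes the Iwahori subgroup at $p$. Since $a<p$, it does normalize it, and $M$ is some $M_n$ or $wM_n$.
\end{proof}

From now on we fix $\eps=1/1000$.

\begin{lemma}\label{ltr}
Let $m,n$ be prime to $p$, with $mn<p^2/4$. Then
$$
M_m\cdot M_n\ll\psi(m)\psi(n)\quad(m\ne n),\qquad
M_m\cdot wM_n\ll p^{\eps/2}\bigl(\psi(m)\psi(n)+\sqrt{pmn}\bigr).
$$
If $\psi(m)\le\sqrt p$, then $M_m$ and $wM_m$ have self-intersection at most $-g\psi(m)$.
\end{lemma}

\begin{proof}
Let $r<p^2/4$ be prime to $p$. In the Eichler--Selberg formula for $T_r$ on $S_2(\Gamma_0(p))$, no non-zero discriminant $t^2-4r$ is divisible by $p^2$. By Hurwitz's class number relation, $\tr T_r$ is therefore $O(\psi(r))$, apart from the term $(p+1)/12$ when $r$ is a square. The formula for $wT_r$ involves the class numbers of $t^2-4pr$ with $p\mid t$. It gives $\tr wT_r\ll p^{\eps/4}(r+\sqrt{pr})$. By M\"obius inversion, $\tr M_r\ll\psi(r)$ for $r>1$, and $\tr wM_r\ll p^{\eps/3}(r+\sqrt{pr})$.

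Write the composite as $M_mM_n=\sum c_rM_r$, with $c_r\ge0$. Then $\sum c_r\psi(r)=\psi(m)\psi(n)$. The coefficient $c_1$ is $\psi(m)$ if $m=n$ and $0$ otherwise. Comparison with $T_mT_n=\sum_{e\mid(m,n)}eT_{mn/e^2}$ gives $\sum c_r\sqrt r\ll p^{\eps/6}\sqrt{mn}$. Now apply the Lefschetz formula $M_m\cdot M_n=2\psi(m)\psi(n)-2\tr(M_mM_n)$, and its analogue with $w$.
\end{proof}

\section{A Liouville Inequality}\label{slio}

Let $V_K$ be the space of regular functions on $Y_{\bar\Q}$ whose poles are no worse than those of $j^K$. For a non-zero $\ph\in V_K\otimes V_K$ we put
$$
\|\ph\|_v=\sup_{a,b\in Y(\C_v)}\frac{|\ph(a,b)|_v}{\max(1,|j(a)|_v)^K\max(1,|j(b)|_v)^K},\qquad \h(\ph)=\sum_v\log\|\ph\|_v .
$$
We shall use the modular unit $U=p^{12}\Delta(p\tau)/\Delta(\tau)$. It has degree $p+1$ over $\Q(j)$, its other conjugates being $\Delta((\tau+b)/p)/\Delta(\tau)$. The conjugates of $U$ and of $U\cdot(j\circ w)$ have integral $q$-expansions, with at most a simple pole in $q$. On the standard fundamental domain they are bounded by $p^{O(1)}/|\Delta|$. Hence
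\begin{equation}\label{eU}
|U|_v\max(1,|j\circ w|_v)\le c_v\max(1,|j|_v),
\end{equation}
with $c_v=1$ for finite $v$ and $c_v=p^{O(1)}$ for infinite $v$.

\begin{proposition}\label{plio}
Let $T=\sum_{n<p}t_nM_n$ be an effective divisor and $B=\sum t_n\psi(n)$. Let $\ph\in V_K\otimes V_K$ be non-zero and vanish along $T$. Let $y,y'$ be non-CM points with $(y,y')\notin T$, and let $H\ge\max(\h(y),\h(y'),\log p)$. If $\ph$ has multiplicity $m$ at $(y,y')$, then
$$
|\la y,Ty'\ra|\le\h(\ph)+O\bigl((K+m)H+B(\log p+H/p)\bigr).
$$
\end{proposition}

\begin{proof}
Expand $\ph$ at $(y,y')$ in the local parameters $j-j(y)$ and $j-j(y')$. Let $c\ne0$ be a coefficient of index $(i,i')$ with $i+i'=m$. In the coordinates $u,u'$ of the discs attached to $y$ and $y'$ at $v$, the corresponding coefficient is $c_v=c\,(dj/du)^i(dj/du')^{i'}$. Put $l_v=\log^+|j(y)|_v+\log^+|j(y')|_v$. We claim that
\begin{equation}\label{eloc}
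\log|c_v|_v\le\log\|\ph\|_v-I_v(y,Ty')+O(Kl_v),
\end{equation}
with a further error $O(K+m)$ when $v$ is infinite.

Let $v$ be finite. Divide $\ph$ by $j^K$ in each variable whose disc contains a cusp. We get a power series in $u,u'$ of Gauss norm at most $\|\ph\|_v$. Let $\Theta_n(u,u')$ be a local equation of the closure of $M_n$. It has Gauss norm $1$, and our series is divisible by $\prod\Theta_n^{t_n}$. The series $\Theta_n(u,0)$ vanishes at the points of $M_ny'$ lying in the disc of $y$. So $\log|\Theta_n(0,0)|_v\le-I_v(y,M_ny')$. Taking terms of lowest degree gives (\ref{eloc}).

Let $v$ be infinite. On the bidisc $|u|\le1/2$, $|u'|\le1/10$ we have $\log|\ph|\le\log\|\ph\|_v+O(K(1+l_v))$. Each non-zero term of $I_v(y,M_ny')$ gives a branch $u=\alpha(u')$ of $M_n$, where $\alpha$ is an automorphism of the unit disc with $|\alpha(0)|<1/10$. These branches are distinct. On the distinguished boundary of the bidisc, $|u-\alpha(u')|\ge3/10$. Divide $\ph$ by all the factors $(u-\alpha(u'))^{t_n}$ and apply Cauchy's inequality. Each factor multiplies the bound for $|c_v|$ by at most $(10|\alpha(0)|)^{t_n}$, and (\ref{eloc}) follows.

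Sum (\ref{eloc}) over $v$ and apply the product formula to $c$. We get
$$
0\le I(y,Ty')\le\h(\ph)+i\,\Omega(y)+i'\,\Omega(y')+O(KH+m).
$$
By (\ref{eiso}) the points of $Ty'$ have height $O(H)$. We conclude by Propositions~\ref{pmum} and~\ref{padj}.
\end{proof}

\section{Conjugate Points Are Almost Orthogonal}\label{sort}

\begin{proposition}\label{port}
Let $\delta>0$, and let $p$ be large in terms of $\delta$. Let $y\ne y'$ be non-CM points of $Y(\bar\Q)$ with $\h(y)=\h(y')=H\ge\sqrt p$. If $(y,y')$ lies on none of the curves $wM_n$, then $|\la y,y'\ra|\le\delta H$.
\end{proposition}

We first treat the pairs lying on a fixed $M_n$.

\subsection{A Special Case}

\begin{lemma}\label{lspec}
Let $n\ge2$, and let $p$ be large in terms of $n$. Let $y$ be a non-CM point, $y'\in M_ny$ and $H=\h(y)+\log p$. Then $|\la y,y'\ra|\ll_n\sqrt{H\log p}+H/p$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of $z\in Y$ with $z\in M_nz$. By Lemma~\ref{ltr}, $M_n\cdot M_1\ll_n1$. If $z=(E,C)\in\Sigma$, then $C$ is stable under an endomorphism of degree $n$ which is not scalar modulo $p$. So $\h(z)\ll_n1$. Moreover, $C$ is stable under all automorphisms of $E$, so $z$ is unramified. Propositions~\ref{pmum} and~\ref{padj} give
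$$
I(y,\Sigma)\ll_n\sqrt{H\log p}+H/p .
$$
It remains to compare $I(y,y')$ with $I(y,\Sigma)$. Let $\Phi_n$ be the modular polynomial.

Suppose that $v$ is finite and $y$ reduces to a smooth point of $\XX$. As in the previous proof, $I_v(y,y')$ is at most the intersection number of $(y,y)$ with the closure of $M_n$. Restrict this closure to the diagonal. The horizontal part is supported on $\Sigma$ and the cusps, with multiplicities $O_n(1)$. Near either cusp, $M_n$ has the same equation as at level one. So the vertical part is the divisor of the leading coefficient of $\Phi_n(X,X)$. Thus $I_v(y,y')\ll_nI_v(y,\Sigma+0+\infty)$, apart from $O_n(1)$ at the places dividing this coefficient.

Suppose that $v\mid p$ and $y=(E,C)$ has supersingular reduction. We claim that $I_v(y,y')\le4\psi(n)\log p$. Otherwise $\Phi_n(X,X)$, whose degree is at most $2\psi(n)$, has roots $c,c'$ with
$$
|j(y)-c|_v<p^{-2},\qquad|j(wy)-c'|_v<p^{-2}.
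$$
For large $p$ these roots are unramified at $p$, and are congruent to $0$ or $1728$ only if equal to it. So there are deformation parameters $s,s'$ for the reductions of $E$ and $E/C$ such that $j-c$ and $j\circ w-c'$ are unit multiples of $s^e$ and $s'^{e'}$, with $e,e'\le3$. Then $|s|_v,|s'|_v<p^{-2/3}$ at $y$. But the deformation ring of the isogeny is regular, with singular special fibre, and $p\in(s,s')^2$ \cite[5.1.1, 13.4.7]{KM85}. This is a contradiction.

Suppose that $v$ is infinite. The lift of $y'$ nearest to $\tau$ is $\alpha\tau$, for a matrix $\alpha$ occurring in $M_n$. By (\ref{epar}),
$$
I_v(y,y')\le3\log^+(1/|u(\alpha\tau)|)+O(\eta_v(y')).
$$
If $\alpha$ is hyperbolic, then $|u(\alpha\tau)|\gg_n1$. If it is parabolic, its $\sqrt n$-th power acts as a non-trivial parabolic element of $\Gamma$, so $|u(\alpha\tau)|\gg_n1/\eta_v(y)$. If it is elliptic, its fixed point $\tau_0$ lies above $\Sigma$, and $|u(\alpha\tau)|\gg_n|u(\tau_0)|$. In all cases $I_v(y,y')\ll_nI_v(y,\Sigma)+\eta_v(y)+\eta_v(y')$.

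Sum over $v$ and use (\ref{ecusp}), (\ref{eeta}) and Proposition~\ref{pmum}.
\end{proof}

\subsection{Proof of Proposition~\ref{port}}

Suppose that there is a sequence of counterexamples with $p\to\infty$. Consider the points
$$
(j_1,j_2,j_3,j_4)=(j(y),j(wy),j(y'),j(wy'))\in\mathbb A^4(\bar\Q).
$$
Passing to a subsequence, we may assume that they lie on an irreducible variety $W$, and that every proper closed subset of $W$ contains only finitely many terms. The heights of all four coordinates tend to infinity, so none of them is constant on $W$.

Call two indices \textsl{related} if the corresponding coordinates satisfy some equation $\Phi_n=0$ on $W$. This is an equivalence relation. As the points are non-CM and $p\to\infty$, the indices $1,2$ are not related, and neither are $3,4$.

Suppose that $1$ is related to $3$ and $2$ to $4$. The two resulting cyclic isogenies from the first curve to the fourth agree up to sign. So $y'\in M_ny$ for a fixed $n\ge2$, contradicting Lemma~\ref{lspec}. If $1$ is related to $4$ and $2$ to $3$, then in the same way $y'\in wM_ny$, which is excluded. Hence one index in $\{1,2\}$ and one in $\{3,4\}$ are related to no other index.

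\paragraph{Monodromy.}
Let $W^\circ\subset W$ be a smooth dense open subset on which no coordinate takes the value $0$ or $1728$. We have a monodromy homomorphism $\pi_1(W^\circ(\C))\to\PSL_2(\Z)^4$, whose four projections have images of finite index. For a large prime $\ell$, each projection therefore surjects onto the simple group $G=\PSL_2(\F_\ell)$.

Suppose that a pair of projections fails to surject onto $G^2$ for infinitely many $\ell$. By Goursat's lemma their squared traces agree. On a finite cover of $W^\circ$, the two rational local systems are then isomorphic. The homomorphisms between them form a Hodge structure of dimension one \cite[4.1.2]{De71}, necessarily of type $(0,0)$. So the two families of elliptic curves are isogenous, and the indices are related.

Thus, for large $\ell$, an index related to no other is independent of each of the other three. Taking commutators, we see that the monodromy group in $G^4$ contains the corresponding factor $G$.

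Fix a large integer $A$, and a prime $\ell$ large in terms of $A$ and $W$. We may assume that $p$ is constant modulo $\ell$. Let $\gamma\mapsto\gamma^*$ be conjugation by $\mathrm{diag}(p,1)$ on $G$, and put
$$
\Gamma^\sharp=\{(\gamma_1,\gamma_2)\in\PSL_2(\Z)^2:\ \gamma_2=\gamma_1^*\text{ in }G\}.
$$
This group has index $|G|$ and does not vary along the sequence. The map $\tau\mapsto(\tau,p\tau)$ sends $Y$ to the algebraic surface $\mathcal Z=\Gamma^\sharp\backslash\HH^2$. By what we have just shown, the inverse image $\tilde W$ of $W^\circ$ in $\mathcal Z^2$ is irreducible.

\paragraph{The auxiliary form.}
Let $k$ be a large multiple of $12$. The holomorphic modular forms $F(\tau_1,\dots,\tau_4)$ for $\Gamma^\sharp\times\Gamma^\sharp$, of weight $k$ in each variable, form a space of dimension $\sim|G|^2(k/12)^4$. We require $F$ to vanish to order $Ak$ along $\{\tau_3=\tau_1,\ \tau_4=\tau_2\}$. The successive leading Taylor coefficients are forms for $\Gamma^\sharp$ of weights $(2k+2i,2k+2i')$, with $i+i'<Ak$. So we impose $O(|G|A^4k^4)$ conditions. As $\ell$ is large, there is a solution $F\ne0$ with algebraic Fourier coefficients. Fix $k$ and $F$.

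A non-zero form of level one and weight $\kappa$ in one variable has order at most $\kappa/4$ at every point. By induction, one in four variables has multiplicity at most $\kappa$. Apply this to the product of the $|G|^2$ translates of $F$. We find that above each point of $W^\circ$ there is a point where $F$ has multiplicity at most $k$.

Let $\tilde F$ run over the finitely many iterated Serre derivatives of $F$ of total order at most $k$. They are modular for $\Gamma^\sharp\times\Gamma^\sharp$, and one of them does not vanish identically on $\tilde W$. Since $\tilde W$ is irreducible, its zeros on $\tilde W$ lie above a proper closed subset of $W$. So, for almost all terms of the sequence, $\tilde F(\tau,p\tau,\tau',p\tau')\ne0$, where $\tau,\tau'$ lie above $y,y'$.

Let $k_1,\dots,k_4$ be the weights of $\tilde F$, and put $F_0=\tilde F^{12}/\prod\Delta(\tau_i)^{k_i}$. This function satisfies a fixed monic equation over $\bar\Q[j_1,\dots,j_4]$, whose $e$-th coefficient has degree at most $ek_i$ in $j_i$. Hence $|F_0|_v\le b_v\prod\max(1,|j_i|_v)^{k_i}$, with constants $b_v$ independent of $p$ and almost all equal to $1$. By (\ref{eU}), the function
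$$
\ph(\tau,\tau')=F_0(\tau,p\tau,\tau',p\tau')\,U(\tau)^{k_2}U(\tau')^{k_4}
$$
belongs to $V_{4k}\otimes V_{4k}$ and satisfies $\h(\ph)\ll_F\log p$. It vanishes along $12(A-1)kM_1$, and $\ph(y,y')\ne0$. Proposition~\ref{plio} gives
$$
|\la y,y'\ra|\le O(H/A)+O_F(\log p+H/p).
$$
The first implied constant is absolute, so this is a contradiction for large $A$. \hfill$\square$

\section{Long Hecke Sums}\label{slon}

Put $Z=p^{1/12}$ and $N=p^{7/12+\eps}$.

\begin{proposition}\label{plon}
Let $r_n$, for $1\le n\le N$, be real numbers with $|r_n|\le(n\max(n,Z))^{-1/2}$. Let $y,y'$ be non-CM points of $Y(\bar\Q)$, possibly equal, and let $H\ge\max(\h(y),\h(y'),\log p)$. Then
$$
\Bigl|\sum_{n\le N}r_n\la y,M_ny'\ra\Bigr|\ll p^{-2\eps}H+p^{11/12+16\eps}.
$$
\end{proposition}

\subsection{The Parameters}

The eigenvalues of $M_n$ on $J$ are $O(p^\eps\sqrt n)$. By Proposition~\ref{padj}, each single term of the sum is therefore $O(p^\eps Z^{-1/2}H)$. So we may discard the term, if there is one, with $(y,y')\in M_n$. We may also assume that all $r_n\ge0$. Put
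$$
t=p^{10},\qquad t_n=\lfloor tr_n\rfloor,\qquad T=\sum t_nM_n,\qquad s=\lceil tp^{-2\eps}\rceil,\qquad K=\lceil tp^{-1/3+5\eps}\rceil .
$$
The rounding error is negligible, so it suffices to estimate $\la y,Ty'\ra/t$. We have
\begin{equation}\label{esums}
\begin{gathered}
B=\sum t_n\psi(n)\ll tN,\qquad\sum t_n\sqrt{\psi(n)}\ll t\sqrt N,\\
\sum t_n^2\psi(n)\ll t^2\log p,\qquad\sum t_n^3\psi(n)\ll t^3/Z .
\end{gathered}
\end{equation}
Let $\LL$ be the line bundle $(j^*\mathcal O(K)\boxtimes j^*\mathcal O(K))(-T)$. Its sections are the elements of $V_K\otimes V_K$ vanishing along $T$.

\subsection{Separating Jets}

\begin{lemma}\label{ljet}
The sections of $\LL$ with multiplicity at least $2s$ at $(y,y')$ form a subspace of codimension at least $s^2/2$.
\end{lemma}

\begin{proof}
Let $F_1,F_2$ be the fibres through $(y,y')$, and $\omega$ the canonical class of $X\times X$. Put $D=\LL-\omega-s(F_1+F_2)$. Numerically $D\equiv(\kappa+B)(F_1+F_2)-T$, where $\kappa=D\cdot F_i\sim tp^{2/3+5\eps}$. By (\ref{eself}) and (\ref{esums}),
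$$
Q:=-(D')^2=2B^2-T^2\le2B^2+2g\sum t_n^2\psi(n)\ll t^2N^2=o(\kappa^2).
$$
So $D^2=2\kappa^2-Q>0$ and $D$ is big. Let $D=D_++D_-$ be its Zariski decomposition, with $D_+$ nef and $D_-=\sum\mu_MM$ effective. Put $\kappa_i=D_+\cdot F_i\le\kappa$. From $D_+^2\ge D^2$ we get $-(D_+')^2\le Q$ and $\kappa_1\kappa_2\ge\kappa^2-Q/2$. In particular,
\begin{equation}\label{eneg}
b:=\max_i D_-\cdot F_i\le Q/(2\kappa)\ll tp^{1/2-3\eps}.
\end{equation}

Every component $M$ of $D_-$ satisfies $D_+\cdot M=0$, so it is not a fibre. Suppose that its degrees $a_1,a_2$ are both at least $p/700$. Then (\ref{eself}) gives $-(M')^2\ll a_1a_2$, and
$$
D_+\cdot M\ge\kappa\sqrt{a_1a_2}-O\bigl(\sqrt{Qa_1a_2}\bigr)>0,
$$
which is impossible. By Lemma~\ref{lrig}, all components of $D_-$ are thus modular correspondences of degree less than $p/700$.

We claim that $\mu_M\le s$ for each of them. Let $\psi$ be the degree of $M$. If $\psi>\sqrt p$, the claim follows from $\mu_M\le b/\psi$. Otherwise $M^2\le-g\psi$ by Lemma~\ref{ltr}. The equation $D_+\cdot M=0$ shows that $-\mu_MM^2$ is at most the intersection of $M$ with the part of $T+D_-$ not supported on $M$. By Lemma~\ref{ltr} again,
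$$
\mu_M\,g\psi\ll p^{\eps/2}\Bigl(\psi\,(B+b)+\sqrt{p\psi}\,\bigl(t\sqrt N+b\bigr)\Bigr).
$$
By (\ref{eneg}) this gives $\mu_M\ll tp^{-5\eps/2}$, proving the claim. The point $(y,y')$ lies on at most one modular correspondence, and is smooth on it. Hence $\lfloor D_-\rfloor$ has multiplicity at most $s$ there.

For a nef and big $\Q$-divisor $P$ on a smooth projective surface, one has $H^i(\omega+\lceil P\rceil)=0$ for $i>0$ \cite{Sa84}. Put
$$
\LL_1=\LL-\lfloor D_-\rfloor=\omega+\lceil D_+\rceil+s(F_1+F_2).
$$
The vanishing theorem applies to $\LL_1-sF_1$, $\LL_1-sF_2$ and $\LL_1-sF_1-sF_2$. By the Koszul complex, the sections of $\LL_1$ surject onto its restriction to the scheme $sF_1\cap sF_2$. So those of multiplicity at least $s$ at $(y,y')$ have codimension $s(s+1)/2$. Multiplying by the equation of $\lfloor D_-\rfloor$ gives the lemma.
\end{proof}

\subsection{Siegel's Lemma and Completion of the Proof}

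The monomials $j^aU^b$ with $b\le p$ and $a+b\le K$ are linearly independent. By Riemann--Roch they span a subspace of $V_K$ of codimension at most $p^2$. Their products in two variables therefore span a subspace $V\subset V_K\otimes V_K$ of codimension at most $4p^3K$.

Let $V(T)\subset V$ consist of the functions vanishing along $T$. Let $V_0\subset V(T)$ consist of those with multiplicity at least $2s$ at $(y,y')$. By Lemma~\ref{ljet},
\begin{equation}\label{edim}
\dim V(T)/V_0\ge s^2/2-4p^3K\ge s^2/3 .
\end{equation}

We now write equations for $V(T)$. For $\ph\in V$ put $\tilde\ph(q,q')=\Delta(q)^K\Delta(q')^K\ph$. The curve $M_n$ is irreducible and has the branch $q'=q^n$ at $(\infty,\infty)$. Suppose that $\ph$ vanishes to order $i$ along $M_n$. Its $i$-th derivative in the second variable then defines a section of a line bundle on the normalization of $M_n$. The degree of this bundle is
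$$
2K(p+1)\psi(n)+i(2g-2)\psi(n)\le2(p+1)\psi(n)(K+i).
$$
So $V(T)$ is defined by the vanishing of the first $O(p\psi(n)(K+i))$ coefficients of the series
$$
\frac1{i!}\frac{\partial^i\tilde\ph}{\partial q'^{\,i}}(q,q^n),\qquad n\le N,\quad 0\le i<t_n .
$$
For a monomial $\ph$, the series $\tilde\ph$ is a product of $O(K)$ factors $E_4$, $\Delta$ and $p^{12}\Delta(p\,\cdot)$. It has integer coefficients and is bounded by $p^{O(K)}$ for $|q|,|q'|\le1-p^{-3}$. By Cauchy's inequalities, the equations of index $(n,i)$ are integral linear forms on $V$ of $\ell_1$-norm $p^{O(K+i)}$.

Choose a complement $V_1$ of $V_0$ in $V$ spanned by monomials, and a maximal independent set of our equations. On $V_1$ the number of unknowns exceeds the number of equations by $\dim V(T)/V_0$. Siegel's lemma, with (\ref{edim}), gives a non-zero $\ph\in V_1\cap V(T)$ with integer coefficients whose logarithms are
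$$
\ll\frac{\log p}{s^2}\sum_n\sum_{i<t_n}p\psi(n)(K+i)^2\ll\frac{p\log p}{s^2}\Bigl(K^2B+\frac{t^3}Z\Bigr)\ll tp^{11/12+16\eps}.
$$
By (\ref{eU}), $\h(\ph)$ satisfies the same bound. Since $\ph\notin V_0$, its multiplicity at $(y,y')$ is less than $2s$. Proposition~\ref{plio} gives
$$
|\la y,Ty'\ra|\ll tp^{11/12+16\eps}+(K+s)H+tN(\log p+H/p).
$$
This proves Proposition~\ref{plon}. \hfill$\square$

\section{Proof of Theorem~\ref{thh}}\label{sproof}

We use a mollifier of the kind familiar from non-vanishing theorems for central $L$-values \cite{IS00}.

\begin{lemma}\label{lmol}
There is a real Hecke operator $R=1+\sum_{n\le N}r_nM_n$, with $r_n\ll p^\eps(n\max(n,Z))^{-1/2}$, whose eigenvalue is $O(1/p)$ on every newform $f\in S_2(\Gamma_0(p))$ such that $wf=-f$ and $L(f,1)=0$.
\end{lemma}

\begin{proof}
For $m\le Z$ put $x_m=\sum_{e\le Z/m}\mu(e)\mu(em)/e$, and put $x_m=0$ for $m>Z$. Then $x_m\ll\log p$, and $\sum_ex_{em}/e=\mu(m)$ for $m\le Z$. Let $\chi(n)=e^{-2\pi n/\sqrt p}$ for $n\le N/Z=p^{1/2+\eps}$, and $\chi(n)=0$ otherwise. Define
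$$
R=\Bigl(\sum_m\frac{x_m}mT_m\Bigr)\Bigl(\sum_n\frac{\chi(n)}nT_n\Bigr).
$$
If $wf=-f$, then $L(f,1)=2\sum a_n(f)n^{-1}e^{-2\pi n/\sqrt p}$. When this vanishes, the second factor of $R$ acts on $f$ as $O(\exp(-p^\eps))$. The first factor acts as $O(p)$, whence the assertion on eigenvalues.

By the Hecke relations,
$$
R=\sum_{k\le N}\frac{\rho_k}kT_k,\qquad\rho_k=\sum_{m\mid k}\sum_e\frac{x_{em}}e\,\chi(ek/m)\ll p^\eps .
$$
For $k\le Z$, all the values of $\chi$ that occur are $1+O(Z^2/\sqrt p)$. So $\rho_k=\sum_{m\mid k}\mu(m)+O(p^{-1/4})$ for such $k$. The coefficient of $M_n$ in $R$ is $\sum_e\rho_{ne^2}/(ne^2)$. Separating the ranges $ne^2\le Z$ and $ne^2>Z$ gives the bound for $r_n$.
\end{proof}

Let $x$ be as in the theorem, and suppose that $H=\h(x)>p^{19/20}$. In what follows $o(\cdot)$ refers to $p\to\infty$ with $d$ fixed. Let $S$ be the set of conjugates of $x$, and put
$$
D=\sum_{y\in S}(y-wy).
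$$
Since $x$ is not reversible, no pair of points of $S$ lies on a curve $wM_n$. In particular $S$ and $wS$ are disjoint. For $y,y'\in S$, Propositions~\ref{padj},~\ref{port} and~\ref{pmum} give respectively
$$
\|y\|^2=H/6+o(H),\qquad\la y,y'\ra=o(H)\quad(y\ne y'),\qquad\la y,wy'\ra\le o(H).
$$
Hence
\begin{equation}\label{elow}
\|D\|^2=2\sum_{y,y'\in S}\bigl(\la y,y'\ra-\la y,wy'\ra\bigr)\ge H/4 .
\end{equation}

The space $J(\Q)\otimes\R$ is the orthogonal sum of its Hecke eigenspaces, indexed by the newforms $f$. If $L(f,1)\ne0$, the quotient of $J$ attached to $f$ has finitely many rational points \cite{KL89,Ka04}, so the eigenspace is zero. As $wD=-D$, only the forms of Lemma~\ref{lmol} occur in $D$. Therefore $\la D,RD\ra\ll\|D\|^2/p$.

On the other hand, all points of $D$ have height $O(H)$. Proposition~\ref{plon} gives
$$
\la D,RD\ra-\|D\|^2=\sum r_n\la D,M_nD\ra\ll d^2\bigl(p^{-\eps}H+p^{11/12+17\eps}\bigr)=o(H),
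$$
because $11/12+17\eps<19/20$. This contradicts (\ref{elow}), and the height bound is proved.

Finally, suppose that $|j(x)|_v>1$ at a finite place. By Tate's uniformization, one of $j(x)$ and $j(wx)$ has a pole at $v$ of order at least $p$. Then $\h(x)+\h(wx)\ge(p\log2)/d$. For large $p$ this contradicts the height bound and (\ref{eiso}). \hfill$\square$

\section{Split Cartan Structures and Isogenies}\label{sapp}

We need the isogeny and period theorems of Masser and W\"ustholz, in the form given by Gaudron and R\'emond \cite[Th\'eor\`emes 1.3 and 1.4]{GR14}.

\begin{proposition}\label{pgr}
Let $k\subset\C$ be a number field of degree at most $d$.
\begin{enumerate}
\item If a non-CM elliptic curve $E$ over $k$ has a cyclic isogeny of degree $n$ over $k$, then $n\ll_d(1+\h(j_E))^2$.
\item Let $(A,L)$ be a polarized abelian surface over $k$, of Faltings height $\h_F(A)$. Let $\omega$ be a period lying in the tangent space of no proper abelian subvariety. Then
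$$
(\deg_LA)^{1/2}\ll_d\|\omega\|_L^2\max\bigl(1,\h_F(A),\log\|\omega\|_L^2\bigr).
$$
\end{enumerate}
\end{proposition}

We also use a tree, as in \cite{El04}. Let $E$ be non-CM. The curves isogenous to $E$ over $\bar\Q$, taken up to isogenies of degree prime to $p$, are the vertices of a $(p+1)$-regular tree. A point $x=(E,C)$ defines the edge joining $E$ to $E/C$. The group of those $\sigma\in\mathrm{Gal}(\bar\Q/\Q)$ for which $E^\sigma$ is isogenous to $E$ acts on this tree with finite orbits. The point $x$ is reversible exactly when some $\sigma$ inverts its edge. The product of two automorphisms inverting different edges is a translation, and has infinite orbits. Hence \textsl{at most one edge can be inverted}.

\paragraph{Proof of Theorem~\ref{tsp}}
Suppose that the image of $\rho_{E,p}$ lies in the normalizer of a split Cartan subgroup. Over a field of degree at most $2d$, the curve $E$ has two distinct subgroups $C_1,C_2$ of order $p$. They define different edges, so one of the points $(E,C_i)$ is not reversible. Theorem~\ref{thh} gives $\h(j_E)\le p^{19/20}$. The composite $E/C_1\to E\to E/C_2$ is cyclic of degree $p^2$. By Proposition~\ref{pgr} and (\ref{eiso}), $p^2\ll_dp^{19/10}$. So $p$ is bounded in terms of $d$. \hfill$\square$

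\paragraph{Proof of Corollary~\ref{csq}}
If $p^2\mid n$, the middle curve of a cyclic isogeny of degree $p^2$ has two independent $p$-isogenies. Hence $p\le p_1(d)$. For each of these finitely many primes, choose $m$ such that $X_0(p^m)$ has gonality greater than $2d$ \cite{Ab96}. This curve has finitely many points of degree at most $d$ \cite{Fr94}. Proposition~\ref{pgr}, applied to their $j$-invariants, bounds the power of $p$ in $n$. \hfill$\square$

\medskip
For Theorem~\ref{tis} we glue two elliptic curves along a subgroup, a device going back to \cite{MW93}. The integrality of $j$ makes the resulting bound linear in $p$.

\begin{lemma}\label{lglue}
Let $E_1,E_2$ be elliptic curves over a number field of degree at most $d$, with subgroups $C_1,C_2$ of order $p$ that are isomorphic as Galois modules. Assume that $E_1$ is non-CM with integral $j$-invariant of height $H\ge p^{1/3}$, and that $\h(j_{E_2})\ll H$. Assume also that either $E_2$ is not isogenous to $E_1$, or $(E_2,C_2)=w(E_1,C_1)$. Then $H\gg_dp$.
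\end{lemma}

\begin{proof}
In a complex embedding, write $E_i=\C/\Lambda_i$ and $C_i=\Lambda_i'/\Lambda_i$. Let $\omega_i$ be a shortest non-zero vector of $\Lambda_i'$. For the principal polarization $L_i$ of $E_i$ we have $\|\omega_i\|^2=1/(p\xi_i)$. Here $\xi_i$ is the imaginary part of the point of the standard fundamental domain representing $E_i/C_i$. The invariant of $E_1/C_1$ is an algebraic integer of height $\gg H$. So we can choose the embedding with $\xi_1\gg H$.

If $\omega_i\in\Lambda_i$ for some $i$, then $\log|j_{E_i}|\gg p$, and we are done. Otherwise some Galois isomorphism $C_1\to C_2$ sends $\omega_1$ to $\omega_2$. Let $A$ be the quotient of $E_1\times E_2$ by its graph. Then $\omega=(\omega_1,\omega_2)$ is a period of $A$.

This period is tangent to no elliptic curve in $A$. This is clear if $E_1$ and $E_2$ are not isogenous. In the other case $\Lambda_2=\Lambda_1'$ and $\Lambda_2'=p^{-1}\Lambda_1$, and tangency would mean $\omega_2\in\Q\omega_1$. Both vectors are primitive in $p^{-1}\Lambda_1$, so we would get $\omega_2=\pm\omega_1\in\Lambda_2$, which is false.

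Put $m_i=\lceil\xi_i\rceil$. The polarization $L_1^{pm_1}\boxtimes L_2^{pm_2}$ descends to $A$, because the graph is cyclic and lies in its kernel. On $A$ it has degree $2pm_1m_2\gg pH$, and $\|\omega\|^2\le4$. Since $\h_F(A)\ll H$, Proposition~\ref{pgr} gives $\sqrt{pH}\ll_dH$.
\end{proof}

\paragraph{Proof of Theorem~\ref{tis}}
Let $x=(E,C)\in Y(K)$ be non-CM and not reversible, with $p$ large. By Theorem~\ref{thh} and Proposition~\ref{pgr}, $j_E$ is integral and its height $H$ satisfies $p^{1/3}\le H\le p^{19/20}$. Let $\lambda$ be the character of $C$, and $\chi_p$ the cyclotomic character modulo $p$. Lemma~\ref{lglue}, applied over an extension of degree at most $12$, excludes each of the following:
\begin{itemize}
\item[(a)] $\lambda^{12}=(\chi_p/\lambda)^{12}$;
\item[(b)] $\lambda^{12}=\lambda'^{12}$, where $\lambda'$ is the character of a subgroup of order $p$ of a curve over $K$ that has height $O(H)$ and is not isogenous to $E$.
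\end{itemize}

Let $K$ be fixed. By \cite[Theorem 1]{LV14}, outside a finite set of primes depending on $K$ there are two possibilities. The first is $\lambda^{12}=\chi_p^6$, which implies (a). The second is $\lambda^{12}=\lambda'^{12}$, where $\lambda'$ is a constituent of $E'[p]\otimes\bar\F_p$ for a CM curve $E'$ over $K$ whose CM field lies in $K$. As $\lambda'^{12}$ takes values in $\F_p$, a large $p$ must split in the CM field. Then $\lambda'$ is the character of a subgroup of $E'$. There are finitely many CM invariants in $K$, so we are in case (b). This proves the first assertion.

Now let $K$ be any quadratic field, with conjugation $\sigma$. Since $E$ has potentially good reduction everywhere, $\lambda^{12}$ is unramified outside $p$. On the inertia group at $\mathfrak p\mid p$ it is the $a_{\mathfrak p}$-th power of the fundamental character of level one, with $0\le a_{\mathfrak p}\le12e_{\mathfrak p}$ \cite{Ra74,Se72}. Hence its restriction to the id\`eles of $\Q$ is $\chi_p^b$, with $b=\sum a_{\mathfrak p}f_{\mathfrak p}\le24$.

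Evaluate this at the prime $2$. We get $\prod_{v\mid2}\pi_v^{12e_v}\equiv2^b$ modulo a prime above $p$, where $\pi_v$ is a Frobenius eigenvalue of an elliptic curve over the residue field at $v$. Both sides range over a finite set independent of $K$, so they are equal for large $p$. Comparing absolute values gives $b=12$. Therefore
$$
\lambda^{12}=(\chi_p/\lambda^\sigma)^{12}.
$$

If $E^\sigma$ is not isogenous to $E$, this is case (b) for the curve $E^\sigma/C^\sigma$. Otherwise $x$ and $x^\sigma$ define edges of the same tree, both fixed pointwise by $\mathrm{Gal}(\bar\Q/K)$. If the edges were different, this group would fix a path of length two, contrary to Theorem~\ref{tsp}. So they coincide, and they have the same orientation because $x$ is not reversible. Then $\lambda^\sigma/\lambda$ is at most quadratic, and we are in case (a). All the constants used here are absolute. \hfill$\square$

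\end{document}
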